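\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Lip}{Lip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Tempered subgroups and the Margulis--Zimmer conjecture for uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every infinite commensurated subgroup of a lattice in a split simple $p$-adic group of rank at least two has finite index. More generally, we prove the Margulis--Zimmer conjecture for all uniform irreducible higher rank lattices in characteristic zero for which at least one simple factor is split or Archimedean. This includes the quaternionic lattices acting on products of trees. The main step is a vanishing theorem for the drift of actions on totally disconnected groups. In the $p$-adic case it rests on the temperedness of root subgroups.
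\end{abstract}

\maketitle

\section{Introduction}

A subgroup $\Lambda$ of a group $\Gamma$ is \emph{commensurated} if $\Lambda\cap\gamma\Lambda\gamma^{-1}$ has finite index in $\Lambda$ for all $\gamma\in\Gamma$. Our first result concerns lattices in a single $p$-adic group, such as $\PGL_n(\QQ_p)$ with $n\ge3$.

\begin{theorem}\label{thm:simple}
Let $k$ be a non-Archimedean local field of characteristic zero and $\mathbf G$ a split adjoint simple $k$-group of rank at least two. Let $\Gamma$ be a lattice in $\mathbf G(k)$. Then every infinite commensurated subgroup of $\Gamma$ has finite index.
\end{theorem}

In geometric terms, whenever $\Gamma$ acts vertex-transitively on an infinite connected locally finite graph, the stabilizers are finite.

Since normal subgroups are commensurated, Theorem~\ref{thm:simple} refines the normal subgroup theorem of Margulis \cite{Mar}. Bader, Gelander and Levit \cite{BGL} recently extended that theorem to confined subgroups, without assuming property (T). The extension to commensurated subgroups was conjectured by Margulis and Zimmer in the late 1970s, see \cite{SW}. Its general form must allow for examples like $\SL_n(\ZZ)\le\SL_n(\ZZ[1/p])$, and it predicts that there are no others.

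We use the language of \cite[\S5]{BGL}. A \emph{standard semisimple group} is a finite product $G=\prod G_i$ with $G_i=\mathbf G_i(k_i)^+$, where $k_i$ is a local field of characteristic zero and $\mathbf G_i$ is an isotropic adjoint absolutely simple $k_i$-group. We call the factor $G_i$ \emph{good} if $k_i$ is Archimedean or $\mathbf G_i$ is $k_i$-split.

\begin{theorem}\label{thm:main}
Let $G$ be a standard semisimple group of rank at least two with at least one good factor. Let $\Gamma$ be a uniform irreducible lattice in $G$ and $\Lambda\le\Gamma$ an infinite commensurated subgroup. Then there is a decomposition $G=G'\times G_T$, where $G_T$ is a possibly empty product of non-Archimedean factors, such that $\Lambda$ has finite index in $\Gamma\cap(G'\times K)$ for some compact open subgroup $K\le G_T$.
\end{theorem}

Here is the arithmetic form of the statement.

\begin{cor}\label{cor:arith}
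Let $\mathbf G$ be an anisotropic, simply connected, absolutely almost simple group over a number field. Let $S$ be a finite set of places, containing the Archimedean ones, such that the $S$-rank of $\mathbf G$ is at least two. Assume that $\mathbf G$ is split at some place in $S$, or isotropic at some Archimedean place. Then every infinite commensurated subgroup of an $S$-arithmetic subgroup of $\mathbf G$ is $S'$-arithmetic for some $S'\subset S$.
\end{cor}

The extra assumption is automatic in type $A_1$. For any $\mathbf G$ the split places have positive density, and in inner type all but finitely many places are split. We do not prove the conjecture in full: the case where every factor is non-Archimedean and non-split is left open (see Remark~\ref{rem:limit}). We do not treat non-uniform lattices or positive characteristic.

The earlier results that we know of rely on unipotent elements, and so concern non-uniform lattices. Venkataramana \cite{Ven} dealt with arithmetic groups of $\QQ$-rank at least two. Shalom and Willis \cite{SW} dealt with Chevalley groups, using bounded generation and Willis' theory of totally disconnected groups \cite{Wil}. Recently Shalom, Venkataramana and Willis \cite{SVW} settled all non-uniform $S$-arithmetic groups of Archimedean rank at least two. Fisher, Mj and van Limbeek \cite{FMvL} treated the related case of a normal subgroup of a lattice with dense commensurator. The lattices in Theorem~\ref{thm:simple} have no unipotent elements, and their ambient group has no connected part to exploit.

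As in \cite{SW}, the classification yields superrigidity with arbitrary totally disconnected locally compact (tdlc) targets.

\begin{cor}\label{cor:targets}
Let $\Gamma\le G$ be as in Theorem~\ref{thm:main} and let $\Gamma\to H$ be a homomorphism with dense image into a non-discrete tdlc group. Then there is a product $G_T$ of non-Archimedean factors and a continuous surjection $H\to G_T$ with compact kernel, such that the composition $\Gamma\to G_T$ is the natural projection.
\end{cor}

The main ingredient concerns actions of $\Gamma$ by automorphisms. Fix a bounded fundamental domain $D$ for $\Gamma\backslash G$ and define $[g]\in\Gamma$ by $g\in[g]D$. Let $|g|$ be the word length with respect to a compact generating set of $G$.

\begin{theorem}[Vanishing of the drift]\label{thm:driftintro}
Let $\Gamma\le G$ be as in Theorem~\ref{thm:main}. Let $\Gamma$ act by automorphisms on a second countable tdlc group with a compact open subgroup $U$. Assume that the stabilizer of $U$ in $\Gamma$ has an unbounded Zariski dense projection to every simple factor. Then
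\[
\int_D\log\big[U:U\cap[xg]U\big]\,dx=o(|g|)\qquad\text{as }g\to\infty .
\]
\end{theorem}

The proof goes as follows. If the drift is positive, a random version of the contraction groups of Baumgartner and Willis \cite{BW} gives a function $F$ on $\Gamma\backslash G$, and from it a density on a flag variety which is invariant under the stabilizer of $U$. This invariance forces $F$ to have heavy tails. On the other hand, $F$ can only decrease slowly along the orbits of a root subgroup $\SL_2(k)$. This subgroup is tempered on $L^2_0(\Gamma\backslash G)$, so it spreads out the level sets of $F$ at the optimal rate, and $F$ has light tails. The two exponents coincide, except for a small gain coming from Zariski density, and this gain gives the contradiction.

\subsection*{Structure of the paper}
In \S\ref{sec:prelim} we collect the results that we quote. Stable subgroups are constructed in \S\ref{sec:stable}. In \S\ref{sec:transfer} we define the function $F$ and dispose of the Archimedean factors. The core of the paper is \S\ref{sec:tails}, which contains the two tail estimates, and \S\ref{sec:drift}, where they are compared to prove Theorem~\ref{thm:driftintro}. A substitute for property (T) is provided in \S\ref{sec:reps}. The remaining statements of the introduction are proved in \S\ref{sec:comm}.

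\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ and $\Gamma$ are as in Theorem~\ref{thm:main}. Irreducibility means that $\Gamma$ projects densely to every proper factor. We write $X=\Gamma\backslash G$, with its invariant probability measure, and $R(g)f(x)=f(xg)$.

By the normal subgroup theorem \cite{Mar}, every non-trivial normal subgroup of $\Gamma$ has finite index. Hence $\Gamma$ injects into each simple factor and has no non-zero homomorphism to $\RR$.

\subsection*{Split tori}
If $G_i$ is Archimedean, $A_i$ denotes a maximal connected split torus. Otherwise, fix a uniformizer $\varpi$ and a maximal split torus of the simply connected cover of $\mathbf G_i$. Let $A_i\le G_i$ be the image of the group of values of its cocharacters at $\varpi$. In both cases $A_i$ is undistorted and $G_i=CA_i^+C$ for a compact set $C$, where $A_i^+$ is the set of dominant elements.

We view $A_i$ inside a real vector space $\fa_i$ with closed positive chamber $\fa_i^+$, on which a root $\alpha$ is the linear form $a\mapsto\log|\alpha(a)|$. If $G_i$ is split and non-Archimedean with residue field of order $q_i$, then each root $\alpha$ has an associated subgroup $L_\alpha$, an image of $\SL_2(k_i)$. The element $z_\alpha=\alpha^\vee(\varpi^{-1})$ of $L_\alpha$ is the vector $(\log q_i)\alpha^\vee$ of $\fa_i$.

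\subsection*{Unitary representations}
By the Howe--Moore theorem \cite{HM}, an unbounded cyclic subgroup of $G$ acts on $X$ in a mixing way. We also need the following standard consequence.

\begin{lemma}\label{lem:HM}
In a unitary representation of $G$, a vector fixed by a subgroup with unbounded projection to $G_i$ is fixed by $G_i$.
\end{lemma}

\begin{proof}
We may assume that there are no non-zero $G_i$-invariant vectors. Let $a_n\to\infty$ in $A_i^+$ and let $r_n$ lie in the product of the other factors. Along a subsequence, $a_n^{-1}ua_n\to e$ for all $u$ in some non-trivial unipotent subgroup of $G_i$. Any weak limit of $a_nr_nv$ is fixed by this subgroup, so it vanishes by the Howe--Moore theorem. By the Cartan decomposition, matrix coefficients tend to zero whenever the $G_i$-coordinate tends to infinity.
\end{proof}

\begin{theorem}\label{thm:quoted}
Consider the representation $L^2_0(X)$.
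\begin{enumerate}
\item Its restriction to any simple factor has a spectral gap.
\item Its restriction to any good factor has a tempered tensor power.
\item If $G_i$ is non-Archimedean, split and of rank at least two, then its restriction to each $L_\alpha\le G_i$ is tempered.
\item If every factor is of the form $\PSL_2(k_i)$ with $k_i$ non-Archimedean, then $\Gamma$ is commensurable with a lattice $\Gamma^c$ such that $L^2_0(\Gamma^c\backslash G)$ is tempered for every simple factor.
\end{enumerate}
\end{theorem}

Part (1) is derived in \cite[\S5]{BGL} from Clozel's theorem \cite{Clo}. Part (2) follows from (1), see \cite{Cow}, \cite{Oh} and \cite[Chapter 5]{GN}. Part (3) is Oh's theorem \cite[Theorem 1.1]{Oh}, applied to the single root $\alpha$ and combined with \cite{CHH}. In part (4), Margulis arithmeticity provides a congruence lattice $\Gamma^c$ in a totally definite quaternion algebra. The claim is then the Ramanujan conjecture for holomorphic Hilbert modular forms \cite{Del,Bla}, transferred by \cite{JL}.

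Let $\tau$ be a unitary representation of a group $L$ such that $\tau^{\otimes k}$ is tempered, and let $\lambda_L$ be the regular representation. H\"older's inequality applied to $(\tau\otimes\bar\tau)^{\otimes k}$ gives, for every probability measure $\sigma$ on $L$,
\begin{equation}\label{eq:holder}
\int|\langle\tau(g)f,f'\rangle|\,d\sigma(g)\le\|\lambda_L(\sigma)\|^{1/2k}\,\|f\|\,\|f'\| .
\end{equation}
In particular every closed non-amenable subgroup of a good factor has a spectral gap on $L^2_0(X)$.

\begin{defn}
Let $L\le G$ be a closed subgroup and $z\in L$. The pair $(L,z)$ \emph{spreads at rate $r>0$} if there are a compact subgroup $K_L\le L$ and a constant $C$ with the following property. Let $x\in X$ be a random point with density $f$, and let $k,k'\in K_L$ be Haar random, all independent. Then for all $n\geq 1$ the density of $xkz^nk'$ has $L^2$-norm at most $C(1+e^{-rn}\|f\|_2)$.
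\end{defn}

\begin{lemma}\label{lem:spread}
If $G_i$ is good and $e\ne z\in A_i$, then $(G_i,z)$ spreads at some rate. In cases (3) and (4) of Theorem~\ref{thm:quoted}, the pair $(L_\alpha,z_\alpha)$ spreads at every rate $r<\log q_i$.
\end{lemma}

\begin{proof}
Take $K_L$ to be a good maximal compact subgroup and let $\sigma_n$ be the law of $kz^nk'$. Then $\|\lambda_L(\sigma_n)\|$ is the value at $z^n$ of the Harish-Chandra function. It decays exponentially, and for $z=z_\alpha$ it is $O(nq_i^{-n})$. Together with \eqref{eq:holder}, this proves the lemma except in case (4), where it proves it for $\Gamma^c$. To pass to $\Gamma$, lift $f$ to $(\Gamma\cap\Gamma^c)\backslash G$ and sum over the fibers above $\Gamma^c\backslash G$. The resulting function dominates $f$, and its $L^1$- and $L^2$-norms are at most a constant times those of $f$.
\end{proof}

\subsection*{Projections of commensurated subgroups}

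\begin{lemma}\label{lem:proj}
Let $\Lambda\le\Gamma$ be infinite and commensurated. Let $G_T$ be the product of the simple factors to which $\Lambda$ has a bounded projection. Then $\Lambda$ projects Zariski densely to every simple factor, $G_T$ has no Archimedean factors, and the closure of the projection of $\Lambda$ to $G_T$ is open.
\end{lemma}

\begin{proof}
The projection of $\Lambda$ to $G_i$ is infinite. The identity component of its Zariski closure is normalized by $\Gamma$, so it is $\mathbf G_i$ by the Borel density theorem.

As $\Lambda$ is infinite and discrete we have $G_T\ne G$, so $\Gamma$ is dense in $G_T$. For $p\le\infty$, let $G_T^{(p)}$ be the product of the factors of $G_T$ over extensions of $\QQ_p$. The closure of $\Lambda$ in $G_T^{(p)}$ is a compact $\QQ_p$-Lie group. Its Lie algebra is normalized by $\Gamma$, hence is an ideal, and it projects non-trivially to every simple factor. So this closure is open, which forces $G_T^{(\infty)}$ to be trivial. Finally, a closed subgroup of a product of pro-$p$ groups over distinct primes is the product of its projections.
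\end{proof}

\subsection*{Locally elliptic groups}
A locally compact group is \emph{locally elliptic} if every compact subset lies in a compact subgroup. Every locally compact group has a largest closed normal locally elliptic subgroup, its \emph{radical}, and the quotient has trivial radical \cite[\S4.D]{CH}.

A tdlc group with a dense increasing union of compact subgroups is locally elliptic. Indeed, a compactly generated open subgroup has the form $\langle B\rangle V$, with $V$ compact open and $B$ a finite subset of the given dense subgroup.

\section{Stable subgroups}\label{sec:stable}

In \S\S\ref{sec:stable}--\ref{sec:drift} the lattice $\Gamma$ acts by automorphisms on a second countable tdlc group $M$, and $U\le M$ is a compact open subgroup. The action preserves the Haar measure, since $\Gamma$ has no homomorphisms to $\RR$ other than zero.

\subsection*{The drift}
For a compact subgroup $J$ and an open subgroup $V$ of $M$, put
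\[
I(V\mid J)=\log[J:J\cap V].
\]
This behaves like a conditional entropy. It is increasing in $J$ and satisfies the chain rule
\[
I(V\cap V'\mid J)=I(V\mid J)+I(V'\mid J\cap V).
\]
If $J_k$ decreases to $J$, or increases to a dense subgroup of $J$, then $I(V\mid J_k)=I(V\mid J)$ for all large $k$.

For a compact open subgroup $V$ and $x\in G$ write $V(x)=[x]V$. The function $\ell(x,y)=I(U(y)\mid U(x))$ is a $\Gamma$-invariant pseudo-metric on $G$, and it is bounded when $x^{-1}y$ stays in a compact set. Define
\[
E(g)=\int_X\ell(x,xg)\,dx,\qquad h(g)=\lim_{n\to\infty}\frac{E(g^n)}n .
\]
The function $E$ is symmetric, subadditive and locally bounded. So the \emph{drift} $h$ is invariant under conjugation, and on $A_i$ it is the restriction of a Weyl-invariant seminorm on $\fa_i$. We say that \emph{the drift vanishes on $G_i$} if this seminorm is zero. By the Cartan decomposition, if the drift vanishes on every factor then $E(g)=o(|g|)$.

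\subsection*{Construction}
Fix $a\in G$. Write $V_n=V(xa^n)$ and $V_B=\bigcap_{n\in B}V_n$ for $B\subset\ZZ$. The \emph{stable subgroup} is
\[
W(x)=\bigcap_V\ \overline{\bigcup_{k}V_{\ge k}},
\]
where $V$ runs over a decreasing basis of compact open subgroups of $M$. It is a Borel function of $x\in G$ for the Chabauty topology, and $W(\gamma x)=\gamma W(x)$ for $\gamma\in\Gamma$. Let
\[
Q=\{q\in G:\ a^{-n}qa^n\text{ is bounded for }n\ge0\}.
\]
If $q\in Q$ then the elements $[xa^n]^{-1}[xqa^n]$, $n\ge0$, lie in a finite set. Hence $V(xqa^n)\supset V'(xa^n)$ for some $V'$ and all $n\ge0$. It follows that $W(xq)=W(x)$.

Let $m_x$ be a Haar measure on $W(x)$, viewed as a measure on $M$. Then
\[
c(x,q)=\log\frac{m_x(U(xq))}{m_x(U(x))}
\]
is a Borel cocycle on $X\times Q$. It is a difference of two logarithms of indices, so
\begin{equation}\label{eq:lip}
|c(x,q)|\le\ell(x,xq)\qquad\text{and}\qquad e^{c(x,q)}\in\QQ .
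\end{equation}
For $q$ in a compact set it takes finitely many values. Its mean $\chi(q)=\int_Xc(x,q)\,dx$ is a locally bounded homomorphism $Q\to\RR$, and $|\chi|\le h$.

\begin{prop}\label{prop:stable}
We have $\chi(a)=h(a)$, and $W(x)$ is locally elliptic for almost every $x$.
\end{prop}

For a single automorphism, the analogous relation between the scale and the contraction group is due to Baumgartner and Willis \cite{BW}. Our proof follows the theory of Pinsker algebras of Rokhlin and Sinai \cite{RS}. All integrals below are over $X$, and we constantly use the invariance of the measure under $a$.

Put $\eta(V)=\int I(V_0\mid V_{\ge1})$. By the chain rule,
\begin{equation}\label{eq:eta}
\int I(V_{[0,n)}\mid V_{\ge n})=n\eta(V),\qquad
\int I(V_{[0,n)}\mid V_n)=n\eta(V)+o(n).
\end{equation}

\begin{lemma}\label{lem:pinsker}
Almost everywhere $I(U_0\mid W\cap U_{\ge1})=I(U_0\mid U_{\ge1})$.
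\end{lemma}

\begin{proof}
Let $V\le U$ be compact open. The chain rule gives
\begin{align*}
\sum_{k=1}^n\int I(U_0\mid U_{\ge1}\cap V_{\ge k})&=\int I(U_{[0,n)}\mid V_{\ge n})\\
&\ge\int I(V_{[0,n)}\mid V_{\ge n})-\int I(V_{[0,n]}\mid U_{[0,n]}).
\end{align*}
Computing the index $[U_n:V_{[0,n]}]$ in two ways shows that
\[
I(V_{[0,n]}\mid U_{[0,n]})=\log[U:V]+I(V_{[0,n)}\mid V_n)-I(U_{[0,n)}\mid U_n).
\]
By \eqref{eq:eta}, the sum above is therefore at least $n\eta(U)-o(n)$. Its terms increase with $k$ and are at most $\eta(U)$, so they tend to $\eta(U)$. This proves the lemma with $\overline{\bigcup_kV_{\ge k}}$ in place of $W$. Now let $V$ decrease.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Lemma~\ref{lem:pinsker} says that almost everywhere $U_{\ge j+1}=(W\cap U_{\ge j+1})U_{\ge j}$ for all $j\in\ZZ$. By iteration and compactness, $U_{\ge k}=(W\cap U_{\ge k})U_\ZZ$. Let $W'$ be the closure of $\bigcup_k(W\cap U_{\ge k})$. Then $W\subset W'U_\ZZ$, so $W=W'(W\cap U_\ZZ)=W'$. In particular $W$ is locally elliptic.

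Put $s_n=\int I(U_0\mid W\cap U_n)$. Then
\begin{align*}
s_n-s_{n-1}&=\int\big(I(U_0\mid W\cap U_n)-I(U_1\mid W\cap U_n)\big)\\
&=\int\big(I(U_0\mid W\cap U_n\cap U_1)-I(U_1\mid W\cap U_n\cap U_0)\big).
\end{align*}
The last integrand is bounded. As $W=W'$, it converges almost everywhere to $I(U_0\mid W\cap U_1)-I(U_1\mid W\cap U_0)=c(x,a)$. Hence $s_n/n\to\chi(a)$.

On the other hand, the chain rule and monotonicity give
\[
I(U_{[0,n)}\mid W\cap U_n)-I(U_0\mid W\cap U_n)\le I(U_{[0,n)}\mid U_n)-I(U_0\mid U_n).
\]
The integral of the first term is at least $\int I(U_{[0,n)}\mid W\cap U_{\ge n})$, which equals $n\eta(U)$ by Lemma~\ref{lem:pinsker}. Using \eqref{eq:eta} we get $s_n\ge E(a^n)-o(n)$. Thus $\chi(a)\ge h(a)$, and the reverse inequality was noted above.
\end{proof}

\section{The transfer function}\label{sec:transfer}

The next lemma is a familiar use of the spectral gap of a commuting group.

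\begin{lemma}\label{lem:cob}
Let $Z\le G$ be a closed subgroup with a spectral gap on $L^2_0(X)$. Let $b:X\times Z\to\RR$ be a Borel cocycle, bounded over compact subsets of $Z$, with mean $\beta:Z\to\RR$. Then there is a real function $F\in L^2(X)$ such that $b(x,a)=\beta(a)+F(xa)-F(x)$ almost everywhere, for every $a$ in the center of $Z$.
\end{lemma}

\begin{proof}
Put $u_q=b(\cdot,q)-\beta(q)\in L^2_0(X)$. If $a$ is central then $(1-R(q))u_a=(1-R(a))u_q$ for all $q\in Z$. Choose a compactly supported probability measure $\mu$ on $Z$ such that $R(\mu)$ has norm less than one on $L^2_0(X)$. Then $F=-(1-R(\mu))^{-1}\int u_q\,d\mu(q)$ is as required.
\end{proof}

\subsection*{Archimedean factors}

\begin{prop}\label{prop:real}
The drift vanishes on every Archimedean factor $G_i$.
\end{prop}

\begin{proof}
Choose a non-trivial one-parameter subgroup $(a_t)$ of $A_i$ whose centralizer $Z$ has a spectral gap on $L^2_0(X)$. If $G$ is not simple, any choice works by Theorem~\ref{thm:quoted}(1). If $G$ is simple, choose $(a_t)$ in the kernel of a root, so that $Z$ is non-amenable.

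Let $c$ be the cocycle associated to $a=a_1$. For a prime $l$, let $c_l$ be the $l$-adic valuation of $e^c$. This is an integer-valued cocycle, and its mean at $a_t$ is $\beta t$ for some $\beta\in\RR$. By Lemma~\ref{lem:cob} there is a function $F$ with $\beta t+F(xa_t)-F(x)\in\ZZ$. So $e^{2\pi iF}$ is an eigenfunction of the flow $(a_t)$ with eigenvalue $e^{-2\pi i\beta t}$. As the flow is mixing, $\beta=0$.

Summing over $l$ gives $h(a_1)=\chi(a_1)=0$. The Weyl conjugates of $a_1$ span $\fa_i$, so $h$ vanishes on $\fa_i$.
\end{proof}

\subsection*{Non-Archimedean factors}
Let $G_j$ be non-Archimedean and let $e\ne\omega\in A_j^+$. Apply \S\ref{sec:stable} with $a=\omega$. The group $Q$ is the product of a proper parabolic subgroup of $G_j$ and of all the other factors. We have $Q=Z(\omega)Q_u$, where $Z(\omega)$ is the centralizer and $Q_u$ is the unipotent radical. Let $Q_u^-$ be the opposite unipotent radical, and let $e^{2\rho_Q(q)}$ be the modulus of $\Ad(q)$ on the Lie algebra of $Q_u$.

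Assume that $Z(\omega)$ has a spectral gap on $L^2_0(X)$, and let $F$ be the function given by Lemma~\ref{lem:cob} for the cocycle $c$. We call it the \emph{transfer function} of $\omega$.

\begin{lemma}\label{lem:Q}
For every $q\in Q$ we have $c(x,q)=\chi(q)+F(xq)-F(x)$ almost everywhere.
\end{lemma}

\begin{proof}
The difference $c'$ of the two sides is a cocycle of mean zero which vanishes at $\omega$. So $c'(x,q)=c'(x\omega^n,\omega^{-n}q\omega^n)$. If $q\in Z(\omega)$, then $c'(\cdot,q)$ is $\omega$-invariant and vanishes by ergodicity. If $q\in Q_u$ then $\omega^{-n}q\omega^n\to e$. It remains to note that $c'(\cdot,u)\to0$ in $L^1(X)$ as $u\to e$. This holds since $c(x,u)$ is bounded and vanishes for those $x\in D$ with $xu\in D$.
\end{proof}

On $\fa_j$ the linear form $\chi$ satisfies $\chi\le h$ and $\chi(\omega)=h(\omega)$. It is invariant under the stabilizer of $\omega$ in the Weyl group. If $s_\beta$ is a simple reflection then $\chi(s_\beta\omega)\le\chi(\omega)$, so $\chi$ is dominant. If $h\neq 0$ on $\fa_j$, then $h$ is a norm, because the root system is irreducible. For the same reason, the angle between two non-zero dominant vectors is bounded away from $\pi/2$. So in that case there is $c_0>0$, independent of $\omega$, with
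\begin{equation}\label{eq:dominant}
\chi(v)\ge c_0\|v\|\qquad\text{for all }v\in\fa_j^+ .
\end{equation}

\section{The tails of the transfer function}\label{sec:tails}

We keep the non-Archimedean factor $G_j$, the element $\omega$ and its transfer function $F$.

\subsection*{Spreading gives light tails}

\begin{prop}\label{prop:light}
Let $L\le Z(\omega)$ be a simple factor of $G$ other than $G_j$, or a root subgroup $L_\alpha\le G_j$. Let $z\in L$ be a non-trivial element of some $A_i$, and assume that $(L,z)$ spreads at rate $r$. Put
\[
b=\inf_{T\in\mathbb N}\big(h(\omega^Tz^{-1})-Th(\omega)\big).
\]
Then $e^{sF}\in L^1(X)$ for every $s>0$ with $sb<2r$.
\end{prop}

\begin{proof}
As $L$ is perfect, $\chi(z)=0$. The quantity $b_T=h(\omega^Tz^{-1})-Th(\omega)$ is therefore non-negative, and it is non-increasing in $T$ by subadditivity. Fix $T$ so large that $sb_T<2r$, and that the element $g=\omega^{-T}z$ is unbounded and satisfies $g^{-n}ug^n\to e$ uniformly for $u$ in compact subsets of $Q_u^-$.

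Let $\varepsilon(t)$ be the measure of the set $\{F\ge t\}$. We may assume that it is positive for all $t$. Let $t$ be large and put
\[
n=\Big\lceil\frac1{2r}\log\frac1{\varepsilon(t)}\Big\rceil .
\]
Choose independently a uniform point $x$ of $\{F\ge t\}$, a uniform element $q$ of a fixed compact identity neighborhood in $Q$, and Haar random $k,k'\in K_L$. Set
\[
x'=xqk,\qquad y=x'g^nk'=xq\,(kz^nk')\,\omega^{-Tn}.
\]
The implied constants below do not depend on $t$.

First, the density of $xq$ has $L^2$-norm at most $\varepsilon(t)^{-1/2}$. By the spreading assumption and the choice of $n$, the density of $y$ is bounded in $L^2(X)$. By the Cauchy--Schwarz inequality there is a constant $t_0$ such that $F(y)\le t_0$ with probability at least $3/4$.

Second, we claim that $\ell(x',x'g^n)/n\to h(g)$ in probability as $t\to\infty$. Let $u$ be an independent uniform element of a compact open subgroup of $Q_u^-$. The product $qku$ has a bounded and compactly supported density on $G$. Since $X$ is compact, $x'u$ has a bounded density on $X$, whatever the law of $x$ is. So $\ell(x'u,x'ug^n)/n\to h(g)$ in probability, by Kingman's theorem and the ergodicity of $g$. As $g^{-n}ug^n$ is bounded, $\ell(x'u,x'ug^n)=\ell(x',x'g^n)+O(1)$. The claim follows.

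Third, $\chi(g)=-Th(\omega)$. By Lemma~\ref{lem:Q} and \eqref{eq:lip}, almost surely
\[
F(y)\ge F(x)-\ell(x',x'g^n)+nTh(\omega)-O(1).
\]
As $h(g)=h(g^{-1})=Th(\omega)+b_T$, these three facts give $t\le(b_T+o(1))n$. Hence $\varepsilon(t)\le e^{-s't}$ for some $s'>s$ and all large $t$.
\end{proof}

\subsection*{An invariant density gives heavy tails}

\begin{prop}\label{prop:heavy}
Let $\Lambda\le\Gamma$ preserve $U$ and have an unbounded Zariski dense projection to $G_j$. Then there is $\delta>0$, independent of $\omega$, with the following property. If $s>0$ satisfies
\begin{equation}\label{eq:threshold}
s\chi(v)\ge2\rho_Q(v)-\delta\|v\|\qquad\text{for all }v\in\fa_j^+,
\end{equation}
then $e^{sF}\notin L^1(X)$.
\end{prop}

\begin{proof}
Let $K$ be a maximal compact subgroup of $G_j$ with $G=KQ$. Let $\pi_Q$ be the quasi-regular representation of $G$ on $G/Q$. We realize it on functions satisfying $f(xq)=e^{-\rho_Q(q)}f(x)$, with the norm of $L^2(K)$.

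By Furstenberg's lemma \cite[\S3.2]{Zim}, the group $\Lambda$ preserves no probability measure on the compact space $G/Q$. So $\pi_Q|_\Lambda$ does not almost have invariant vectors. There are only finitely many possibilities for $Q$. Hence there are a finitely supported probability measure $\mu$ on $\Lambda$ and $\theta<1$, both independent of $\omega$, with $\|\pi_Q(\mu)\|\le\theta$.

Define a function on $G$ by
\[
\varphi(x)=F(x)+\log\frac{m_x(U)}{m_x(U(x))}.
\]
Since $\Lambda$ preserves $U$, and by Lemma~\ref{lem:Q}, we have
\[
\varphi(\lambda x)=\varphi(x)\quad(\lambda\in\Lambda),\qquad\varphi(xq)=\varphi(x)-\chi(q)\quad(q\in Q)
\]
almost everywhere. After changing $\varphi$ on a null set, the second identity holds everywhere. Moreover $\varphi-F$ is essentially bounded on compact sets.

Suppose that $e^{sF}\in L^1(X)$. Then $e^{s\varphi}$ is integrable on $K$. Let $f$ be the vector of $\pi_Q$ whose restriction to $K$ is $e^{s\varphi/2}$. For $\lambda\in\Lambda$ and $k\in K$ write $\lambda k=k'q(\lambda,k)$ with $k'\in K$ and $q(\lambda,k)\in Q$. Then $\varphi(k')=\varphi(k)+\chi(q(\lambda,k))$, and so
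\[
\langle\pi_Q(\lambda^{-1})f,f\rangle=\int_Kf(k)^2\exp\Big(\big(\tfrac s2\chi-\rho_Q\big)(q(\lambda,k))\Big)\,dk .
\]
Write the $G_j$-coordinate of $\lambda$ as $c_1ac_2$, with $a\in A_j^+$ and $c_1,c_2$ in a fixed compact set. The set $Q_u^-Q$ is open and conull. So there is a compact set $B\subset Q_u^-$, independent of $\lambda$, such that those $k$ with $c_2k\in BQ$ carry at least half of the measure $f^2\,dk$. The set $aBa^{-1}$ is bounded uniformly in $a$. Thus for such $k$, the $G_j$-coordinate of $q(\lambda,k)$ equals $a$ up to bounded factors in $Q$. The other coordinates do not affect $\chi$ or $\rho_Q$. By \eqref{eq:threshold},
\[
\langle\pi_Q(\lambda^{-1})f,f\rangle\ge c_f\,e^{-\delta\|a\|/2}
\]
for some $c_f>0$ independent of $\lambda$.

If $\lambda$ is the inverse of a product of $n$ elements in the support of $\mu$, then $\|a\|\le C_\mu n$. Hence $\theta^n\|f\|^2\ge c_fe^{-\delta C_\mu n/2}$ for all $n$. This is absurd if $\delta$ was chosen with $e^{-\delta C_\mu/2}>\theta$.
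\end{proof}

\section{Vanishing of the drift}\label{sec:drift}

We first compare the two estimates inside a single split factor. The rate $\log q_j$ of Lemma~\ref{lem:spread} is exactly what is needed.

\begin{prop}\label{prop:split}
Let $G_j$ be non-Archimedean, split and of rank at least two. Assume that a subgroup $\Lambda\le\Gamma$ preserving $U$ has an unbounded Zariski dense projection to $G_j$. Then the drift vanishes on $G_j$.
\end{prop}

\begin{proof}
Suppose not. For a root $\alpha$ and a vector $v\in\ker\alpha$ put
\[
h'(v;\alpha^\vee)=\inf_{t>0}\frac{h(v+t\alpha^\vee)-h(v)}t .
\]
By convexity the infimum is the limit as $t\to0$. By Weyl invariance it is non-negative, and it does not change if $\alpha^\vee$ is replaced by $-\alpha^\vee$. Let $2\kappa$ be the infimum of $h'(\omega;\alpha^\vee)$ over all roots $\alpha$ and all non-trivial $\omega\in A_j\cap\ker\alpha$. By homogeneity and continuity,
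\begin{equation}\label{eq:corner}
h(v+t\alpha^\vee)-h(v)\ge2\kappa t\qquad\text{for all }\alpha,\ v\in\ker\alpha\text{ and }t>0 .
\end{equation}

Let $\varepsilon>0$. Choose $\omega$ and $\alpha$ as above with $h'(\omega;\alpha^\vee)<2(\kappa+\varepsilon)$. We may assume that $\omega$ is dominant. The group $L_\alpha$ centralizes $\omega$, so the transfer function $F$ is defined. Apply Proposition~\ref{prop:light} to $(L_\alpha,z_\alpha)$. Here $b=(\log q_j)\,h'(\omega;\alpha^\vee)$, and by Lemma~\ref{lem:spread} we may take any $r<\log q_j$. We obtain
\begin{equation}\label{eq:moment}
e^{sF}\in L^1(X)\qquad\text{for }s=\frac1{\kappa+\varepsilon}.
\end{equation}

We claim that $\chi\ge2\kappa\rho_Q$ on $\fa_j^+$. Let $\rho$ be the half sum of the positive roots. Let $v$ be an interior point of $\fa_j^+$ at which $h$ is differentiable, and let $\beta$ be a simple root. Write $v=v_0+t\beta^\vee$ with $\beta(v_0)=0$ and $t>0$. Convexity and \eqref{eq:corner} give
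\[
dh_v(\beta^\vee)\ge2\kappa=2\kappa\rho(\beta^\vee).
\]
Dominant vectors are non-negative combinations of simple coroots. Therefore the Lipschitz function $h-2\kappa\rho$ on $\fa_j^+$ is non-decreasing in every dominant direction.

Now let $v\in\fa_j^+$, and let $\bar v$ be its average over the stabilizer of $\omega$ in the Weyl group. Then $\bar v$ is dominant, and so is $\omega-t\bar v$ for small $t>0$. Since $\chi\le h$ with equality at $\omega$,
\[
\chi(v)=\chi(\bar v)\ge\frac{h(\omega)-h(\omega-t\bar v)}t\ge2\kappa\rho(\bar v)=2\kappa\rho_Q(v).
\]
This proves the claim.

If $\kappa>0$, the claim gives $s\chi\ge\frac{\kappa}{\kappa+\varepsilon}\,2\rho_Q$ on $\fa_j^+$. If $\kappa=0$, then \eqref{eq:dominant} gives $s\chi(v)\ge c_0\|v\|/\varepsilon$ there. In both cases \eqref{eq:threshold} holds once $\varepsilon$ is small enough. So \eqref{eq:moment} contradicts Proposition~\ref{prop:heavy}.
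\end{proof}

\begin{theorem}\label{thm:drift}
Let $\Lambda\le\Gamma$ preserve $U$ and project Zariski densely to every simple factor. Assume that the drift vanishes on every non-Archimedean factor to which $\Lambda$ has a bounded projection. Then $E(g)=o(|g|)$.
\end{theorem}

\begin{proof}
We first find a good factor $G_i$ on which the drift vanishes. Proposition~\ref{prop:real}, the assumption, or Proposition~\ref{prop:split} provides one, unless every good factor is non-Archimedean, has rank one, and receives an unbounded projection of $\Lambda$. By arithmeticity all factors have the same absolute type. So in the remaining case every factor is of the form $\PSL_2(k_i)$ with $k_i$ non-Archimedean, there are at least two factors, and $\Lambda$ is unbounded in each.

In this case let $z_i$ be the element $z_\alpha$ of $G_i$, and write $h(z_i)=2\kappa_i\log q_i$. Choose $i$ with $\kappa_i$ minimal, and suppose that $\kappa_i>0$. Take $\omega=z_j$ for some $j\ne i$. Then $\chi=2\kappa_j\rho_Q$ on $\fa_j$. Apply Proposition~\ref{prop:light} to $(G_i,z_i)$. Here $b\le2\kappa_i\log q_i$ and any $r<\log q_i$ is allowed. So $e^{sF}\in L^1(X)$ for all $0<s<1/\kappa_i$. As $\kappa_j\ge\kappa_i$, this contradicts Proposition~\ref{prop:heavy}. Thus $\kappa_i=0$.

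Now let $G_i$ be a good factor on which the drift vanishes, and suppose that the drift does not vanish on some factor $G_j$. Then $G_j$ is non-Archimedean and $\Lambda$ is unbounded in it. Take any non-trivial $\omega\in A_j^+$ and $z\in A_i$. Proposition~\ref{prop:light} applies to $(G_i,z)$ with $b=0$, so $e^{sF}\in L^1(X)$ for all $s>0$. By \eqref{eq:dominant}, this again contradicts Proposition~\ref{prop:heavy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:driftintro} of the introduction]
Apply Theorem~\ref{thm:drift} to the stabilizer of $U$.
\end{proof}

\begin{remark}\label{rem:limit}
Proposition~\ref{prop:heavy} leaves only the small margin $\delta$, so the sharp rate in Lemma~\ref{lem:spread} is essential. The rank one Levi subgroups of a non-split group need not be tempered on $L^2_0(X)$. This is why the method requires a good factor.
\end{remark}

\section{Unitary representations of the lattice}\label{sec:reps}

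The next proposition takes the place of property (T). Its proof plays the two factors of a product against each other, in the spirit of Margulis \cite{Mar}, of \cite{BGL} and of Machado and Yifrach \cite{MY}.

Let $\pi$ be a unitary representation of $\Gamma$ on $\mathcal H$. The induced representation $\Ind\pi$ consists of the functions $\Phi:G\to\mathcal H$ with $\Phi(\gamma x)=\pi(\gamma)\Phi(x)$ and $\|\Phi\|^2=\int_X|\Phi|^2<\infty$. The group $G$ acts on it by $R$.

\begin{prop}\label{prop:extend}
If $\Ind\pi$ almost has invariant vectors, then some non-zero subrepresentation of $\pi$ extends to a unitary representation of $G$.
\end{prop}

\begin{proof}
If $G$ is simple, it has property (T) and $\pi$ has a non-zero invariant vector. Otherwise we change notation and write $G=G_1\times G_2$, where $G_2$ is a good simple factor.

Let $\nu_i$ be a smooth, symmetric, compactly supported probability density on $G_i$ with generating support. Put $\mu_i=\nu_i*\nu_i$ and $P_i=R(\mu_i)$. By Theorem~\ref{thm:quoted} and \eqref{eq:holder} there is $\tau>0$ such that all $\phi\in L^2_0(X)$ satisfy
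\begin{equation}\label{eq:gaps}
\|P_1\phi\|\le e^{-\tau}\|\phi\|,\qquad\int|\langle R(g)\phi,\phi\rangle|\,d\mu_2^{*2n}(g)\le e^{-2\tau n}\|\phi\|^2 .
\end{equation}
Let $\varepsilon>0$ be small, and let $\mathcal E_i\subset\Ind\pi$ be the spectral subspace of $P_i$ for $[e^{-\varepsilon},1]$. The space $\mathcal E_1$ is $G_2$-invariant and $\mathcal E_2$ is $G_1$-invariant. By assumption there is a non-zero $\Phi_0\in\mathcal E_1\cap\mathcal E_2$. Put
\[
\Lip(\Phi)=\sup_{x\in G,\ e\ne g\in G_2}\frac{|\Phi(xg)-\Phi(x)|}{\|\Ad g-1\|}.
\]
Being in the range of $P_1P_2$, the function $\Phi_0$ is continuous and bounded, and $\Lip(\Phi_0)<\infty$. There is $b>0$ such that $\Lip(R(g)\Phi)\le e^{bn}\Lip(\Phi)$ for all $g$ in the support of $\mu_2^{*n}$.

\emph{Step 1: a pointwise bound.} We claim that there are $C,d>0$, independent of $\varepsilon\le1$, such that every continuous $\Phi\in\mathcal E_1$ satisfies
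\begin{equation}\label{eq:sup}
\sup|\Phi|\le Ct^{-\varepsilon d/\tau}\|\Phi\|+t\Lip(\Phi)\qquad(0<t\le1).
\end{equation}
Let $\psi_t$ be the uniform probability density on $\{g\in G_2:\|\Ad g-1\|\le t\}$. It is bounded by $Ct^{-d}$ for suitable $C$ and $d$, and $|\Phi-R(\psi_t)\Phi|\le t\Lip(\Phi)$. For $m\ge1$ write $\Phi=P_1^m\tilde\Phi$ with $\|\tilde\Phi\|\le e^{\varepsilon m}\|\Phi\|$. As $X$ is compact, the operator $R(\psi_t)P_1:L^2(X)\to L^\infty(X)$ has norm at most $Ct^{-d}$. Split the scalar function $|\tilde\Phi|$ into its mean and a function in $L^2_0(X)$. By \eqref{eq:gaps},
\[
|R(\psi_t)\Phi|\le R(\psi_t)P_1^m|\tilde\Phi|\le\big(1+Ct^{-d}e^{-\tau(m-1)}\big)e^{\varepsilon m}\|\Phi\|.
\]
Taking $m=1+\lceil(d/\tau)\log(1/t)\rceil$ proves the claim.

\emph{Step 2: constant inner products.} Fix $g_1\in G_1$ and $g_2\in G_2$. Put $\Phi=R(g_2)\Phi_0\in\mathcal E_1$ and $\Psi=R(g_1)\Phi_0\in\mathcal E_2$. Let $\phi\in C(X)$ have mean zero. For $y\in X$ define
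\[
\Phi_{n,y}=\int\phi(yg)\,R(g)\Phi\,d\mu_2^{*n}(g)\in\mathcal E_1 ,
\]
so that $P_2^n(\phi\Phi)(x)=\Phi_{n,\Gamma x}(x)$. We have $\Lip(\Phi_{n,y})=O(e^{bn})$. Expanding the square and using \eqref{eq:gaps} gives $\int_X\|\Phi_{n,y}\|^2dy=O(e^{-2\tau n})$. Apply \eqref{eq:sup} to $\Phi_{n,y}$ with $t=e^{-(b+\tau)n}$, and put $B=d(b+\tau)/\tau$. We get $\|P_2^n(\phi\Phi)\|=O(e^{(B\varepsilon-\tau)n})$. As $\Psi\in\mathcal E_2$,
\[
|\langle\phi\Phi,\Psi\rangle|=|\langle P_2^n(\phi\Phi),P_2^{-n}\Psi\rangle|=O\big(e^{((B+1)\varepsilon-\tau)n}\big).
\]
We choose $\varepsilon<\tau/(B+1)$, so that $\langle\phi\Phi,\Psi\rangle=0$. Since $\phi$ was arbitrary, the continuous function $x\mapsto\langle\Phi_0(xg_2),\Phi_0(xg_1)\rangle$ is constant.

\emph{Step 3: conclusion.} It follows that $x\mapsto\langle\Phi_0(xg),\Phi_0(x)\rangle$ is constant for every $g\in G$. Integrating over $X$ gives
\[
\langle\Phi_0(g),\Phi_0(g')\rangle=\langle R(g)\Phi_0,R(g')\Phi_0\rangle\qquad(g,g'\in G).
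\]
So $R(g)\Phi_0\mapsto\Phi_0(g)$ extends to an isometry from the $G$-representation generated by $\Phi_0$ into $\mathcal H$. This isometry is $\Gamma$-equivariant.
\end{proof}

\section{Commensurated subgroups}\label{sec:comm}

Let $\Lambda\le\Gamma$ be infinite and commensurated. Write $G=G'\times G_T$ with $G_T$ as in Lemma~\ref{lem:proj}, and let $K$ be the closure of the projection of $\Lambda$ to $G_T$. Put $\Gamma_0=\Gamma\cap(G'\times K)$. This is a uniform lattice in $G'\times K$, so it is finitely generated.

\subsection*{The completion}
Let $H_\Lambda$ be the closure of the image of $\Gamma$ in the group of permutations of $\Gamma/\Lambda$. This is the Schlichting completion, see \cite[\S3]{SW}. Let $H$ be the closure of the diagonal image of $\Gamma$ in $H_\Lambda\times G_T$, and let $p:H\to G_T$ be the projection. The group $H$ is second countable and tdlc. The closure $\bar\Lambda$ of $\Lambda$ is a compact open subgroup of $H$, and its preimage in $\Gamma$ is $\Lambda$. As $p(\bar\Lambda)=K$ is open, the map $p$ is open and surjective.

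Let $N=\ker p$. The open subgroup $p^{-1}(K)=N\bar\Lambda$ is the closure of $\Gamma_0$, so it is compactly generated. Hence so is its cocompact subgroup $N$. We must show that $N$ is compact, for then $[\Gamma_0:\Lambda]=[N\bar\Lambda:\bar\Lambda]$ is finite.

Let $N_0$ be the locally elliptic radical of $N$ and put $M=N/N_0$. The group $H$, and with it $\Gamma$, acts on $M$ by conjugation. The image $U$ of $N\cap\bar\Lambda$ in $M$ is a compact open subgroup preserved by $\Lambda$.

\begin{lemma}\label{lem:bounded}
For this action, the drift vanishes on every factor of $G_T$.
\end{lemma}

\begin{proof}
Let $a\in G_T$ and let $W$ be the corresponding stable subgroup of $M$. As $G'$ commutes with $a$, we may view $W$ as a function on $G_T$. It satisfies $W(p(\gamma)y)=\gamma W(y)$ for $\gamma\in\Gamma$.

Let $n\in N$ and choose $\gamma_k\in\Gamma$ with $\gamma_k\to n$ in $H$. Then $p(\gamma_k)\to e$, so $W(p(\gamma_k)y)\to W(y)$ locally in measure. On the other hand $\gamma_kW(y)\to nW(y)$ for every $y$. Letting $n$ run over a countable dense subset of $N$, we see that $W(y)$ is normal in $M$ for almost every $y$. It is also locally elliptic, by Proposition~\ref{prop:stable}. Since $M$ has trivial radical, $W$ is trivial almost everywhere. So $h(a)=\chi(a)=0$.
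\end{proof}

\begin{lemma}\label{lem:discrete}
The group $M$ is discrete.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:proj} and~\ref{lem:bounded}, Theorem~\ref{thm:drift} applies and gives $E(g)=o(|g|)$. Let $\pi$ be the representation of $\Gamma$ on $L^2(M)$, with the Haar measure normalized so that $U$ has measure one. It extends to a unitary representation of $H$. The unit vector $\Phi(x)=1_{U(x)}$ of $\Ind\pi$ satisfies
\[
\langle R(g)\Phi,\Phi\rangle=\int_Xe^{-\ell(x,xg)}\,dx\ge e^{-E(g)}
\]
by Jensen's inequality. So $R(\mu)$ has norm one for every compactly supported probability measure $\mu$ on $G$, and $\Ind\pi$ almost has invariant vectors.

By Proposition~\ref{prop:extend} there is a non-zero closed $\Gamma$-invariant subspace $\mathcal C\subset L^2(M)$ on which $\pi$ extends to a unitary representation $\sigma$ of $G$. The subspace $\mathcal C$ is $H$-invariant, since $\Gamma$ is dense in $H$. So it contains a unit vector $v$ fixed by an open subgroup of $H$, and hence by a finite index subgroup of $\Lambda$. That subgroup is unbounded in every factor of $G'$, so $v$ is fixed by $\sigma(G')$ by Lemma~\ref{lem:HM}. If $\gamma_k\to n\in N$, then $\pi(\gamma_k)v=\sigma(p(\gamma_k))v\to v$. Thus $v$ is invariant under the inner automorphisms of $M$.

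Consider the matrix coefficient $f(m)=\langle\lambda_M(m)v,v\rangle$ of the left regular representation. It is continuous, vanishes at infinity and is invariant under conjugation. The set $\{f=1\}$ is a compact normal subgroup of $M$, so it is trivial. The sets $\{|f-1|\le\varepsilon\}$ with $0<\varepsilon<1$ are compact invariant identity neighborhoods with trivial intersection, so one of them lies in $U$. Therefore the intersection of all conjugates of $U$ in $M$ is open. It is also compact and normal, hence trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} of the introduction]
The group $M$ is discrete and finitely generated. So its centralizer $C$ in $\bar H=H/N_0$ is an open normal subgroup. The image of $C$ in $G_T$ is open and normal, hence equal to $G_T$. Thus $\bar H=MC$, and $\bar H/C\cong M/Z(M)$ is a discrete quotient of $\Gamma$. The kernel of this quotient map contains a finite index subgroup of $\Lambda$. By the normal subgroup theorem, $M/Z(M)$ is finite.

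By Schur's theorem, $M$ has a finite commutator subgroup. As $M$ has no non-trivial finite normal subgroups, $M\cong\ZZ^d$ for some $d\ge0$. So $\bar H$ is a central extension of $G_T$ by $\ZZ^d$. It has a continuous section, because $G_T$ is totally disconnected.

The group $G_T$ acts properly on a product of Bruhat--Tits buildings, and the quotient is a closed chamber. Hence its continuous cohomology group $H^2_c(G_T,\RR)$ vanishes \cite[Chapter X]{BoW}. Therefore every homomorphism $M\to\RR$ extends to a continuous homomorphism $\bar H\to\RR$. The latter vanishes on the dense image of $\Gamma$. We conclude that $d=0$.

So $N=N_0$ is both locally elliptic and compactly generated, and is therefore compact. Hence $\Lambda$ has finite index in $\Gamma_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple} and Corollary~\ref{cor:arith}]
A lattice in $\mathbf G(k)$ is uniform \cite[Chapter IX]{Mar}, and a finite index subgroup of it lies in $G=\mathbf G(k)^+$. Apply Theorem~\ref{thm:main}. As $\Lambda$ is infinite, $G_T$ is trivial. This gives Theorem~\ref{thm:simple}.

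In the corollary, let $G$ be the product of the adjoint groups $\mathbf G^{\mathrm{ad}}(k_v)^+$ over the isotropic places $v\in S$. The $S$-arithmetic group maps, with finite kernel, onto a uniform lattice in $G$. This lattice is irreducible by strong approximation, and $G$ has a good factor by assumption. Apply Theorem~\ref{thm:main} and let $S'$ be obtained from $S$ by removing the places of $G_T$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:targets}]
Let $V$ be a compact open subgroup of $H$ and $\Lambda$ its preimage in $\Gamma$. Then $\Lambda$ is commensurated, and it is infinite because $H$ is not discrete. Take $G_T$ and $K$ as in Theorem~\ref{thm:main}, and let $J$ be the closure of $\Gamma$ in $H\times G_T$. Since $\Lambda$ has finite index in $\Gamma\cap(G'\times K)$, the preimages of both $V$ and $K$ in $J$ are compact. So both projections of $J$ are proper, and hence surjective. The kernel of $J\to H$ is a compact normal subgroup of $G_T$, so it is trivial. The map $H\cong J\to G_T$ is as required.
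\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} U. Bader, T. Gelander and A. Levit, \emph{Spectral gap for products and a strong normal subgroup theorem}, arXiv:2411.07033.

\bibitem{BW} U. Baumgartner and G. Willis, \emph{Contraction groups and scales of automorphisms of totally disconnected locally compact groups}, Israel J. Math. 142 (2004).

\bibitem{Bla} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative geometry and number theory, Vieweg, 2006.

\bibitem{BoW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, AMS, 2000.

\bibitem{Clo} L. Clozel, \emph{D\'emonstration de la conjecture $\tau$}, Invent. Math. 151 (2003).

\bibitem{CH} Y. Cornulier and P. de la Harpe, \emph{Metric geometry of locally compact groups}, EMS, 2016.

\bibitem{Cow} M. Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. 739, Springer, 1979.

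\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem{Del} P. Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974).

\bibitem{FMvL} D. Fisher, M. Mj and W. van Limbeek, \emph{Commensurators of normal subgroups of lattices}, J. \'Ec. polytech. Math. 11 (2024).

\bibitem{GN} A. Gorodnik and A. Nevo, \emph{The ergodic theory of lattice subgroups}, Ann. of Math. Studies 172, Princeton, 2010.

\bibitem{HM} R. Howe and C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979).

\bibitem{JL} H. Jacquet and R. Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{MY} S. Machado and Y. Yifrach, \emph{Local spectral gap and the Stuck--Zimmer conjecture}, arXiv:2609.39424.

\bibitem{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

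\bibitem{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

\bibitem{RS} V. Rokhlin and Ya. Sinai, \emph{Construction and properties of invariant measurable partitions}, Dokl. Akad. Nauk SSSR 141 (1961).

\bibitem{SVW} Y. Shalom, T. N. Venkataramana and G. Willis, \emph{The Margulis--Zimmer conjecture for non-uniform arithmetic groups}, arXiv:2607.17078.

\bibitem{SW} Y. Shalom and G. Willis, \emph{Commensurated subgroups of arithmetic groups, totally disconnected groups and adelic rigidity}, Geom. Funct. Anal. 23 (2013).

\bibitem{Ven} T. N. Venkataramana, \emph{On Zariski dense subgroups of arithmetic groups}, J. Algebra 108 (1987).

\bibitem{Wil} G. Willis, \emph{The structure of totally disconnected, locally compact groups}, Math. Ann. 300 (1994).

\bibitem{Zim} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

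\end{thebibliography}

\end{document}
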